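\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frP}{\mathfrak{P}}
\newcommand{\Fl}{{\mathscr{F}\ell}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\lalg}{\mathrm{lalg}}
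\newcommand{\an}{\mathrm{an}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\cont}{\mathrm{cont}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\GM}{\mathrm{GM}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\hy}{\text{-}}
\newcommand{\ox}{\otimes}
\newcommand{\hox}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\CE}{CE}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
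\numberwithin{equation}{section}

\title{Partially de Rham representations in the completed cohomology of unitary Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\rho$ be a two-dimensional absolutely irreducible Galois representation occurring in the completed cohomology of a unitary Shimura curve, and let $\Pi(\rho)$ be the associated Banach representation of $\GL_2(L)$. For every set $J$ of embeddings of $L$, we show that $\Pi(\rho)$ has nonzero locally analytic vectors which are algebraic along $J$ if and only if $\rho$ is $J$-de Rham with distinct $J$-Hodge--Tate weights. This was conjectured by Qiu and Su, who proved the ``only if'' part. Nothing is assumed about the embeddings outside $J$, the slopes, or the residual representation. The proof goes through a $p$-adic Jacquet--Langlands correspondence for partially algebraic vectors, which we establish in both directions.
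\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Statement of main results}
Let $L/\Q_p$ be a finite extension, $E/\Q_p$ a large finite coefficient field, and $\Sigma$ the set of embeddings $L\hookrightarrow E$. Under the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$, de Rham representations with distinct Hodge--Tate weights are detected by locally algebraic vectors. For general $L$, both properties make sense one embedding at a time, and they are expected to match embedding by embedding. We prove this for the Banach representations cut out of the completed cohomology of unitary Shimura curves.

We work in the setting of Qiu and Su \cite[\S 3.1]{QS}. Thus $F/F^+$ is a CM extension, $v=ww^c$ is a split place above $p$ with $F_w=L$, and $G$ is the unitary similitude group of \emph{loc.\ cit.}, with $G(\bbA^\infty)=\GL_2(L)\times G^v$. Its Shimura curves $X_K$ are projective over $F$. For a sufficiently small tame level $K^v\subset G^v$, let $\tilde H^i=\tilde H^i(K^v,E)$ be their cohomology completed at $v$. A continuous representation $\rho:\Gal_F\to\GL_2(E)$ gives an admissible unitary Banach representation of $\GL_2(L)$,
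\[
\Pi(\rho)=\Hom_{E[\Gal_F]}(\rho,\tilde H^1).
\]

Let $J\subset\Sigma$ and $J^c=\Sigma\setminus J$. We say that $\rho$ is \emph{$J$-de Rham} if the $\sigma$-component of $D_{\mathrm{dR}}(\rho|_{\Gal_L})$ has dimension $2$ for all $\sigma\in J$. Write $\mathfrak{gl}_2(L)\ox_{\Q_p}E=\prod_{\sigma}\frg_\sigma$ and $\frg_J=\prod_{\sigma\in J}\frg_\sigma$. By a \emph{$J$-algebraic representation} we mean one of the form $\bigotimes_{\sigma\in J}(\Sym^{a_\sigma}\ox\det^{b_\sigma})\circ\sigma$ with integers $a_\sigma\ge0$ and $b_\sigma$. For a Banach representation $\Pi$, the space $\Pi^{J^c\hy\la,J\hy\lalg}$ is the sum of the images of all $\frg_J$-linear maps from $J$-algebraic representations to $\Pi^{\la}$.

\begin{theorem}\label{main}
Let $\rho:\Gal_F\to\GL_2(E)$ be continuous and absolutely irreducible, with $\Pi(\rho)\ne0$. For every $J\subset\Sigma$, the following are equivalent.
\begin{enumerate}[(1)]
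\item $\Pi(\rho)^{J^c\hy\la,J\hy\lalg}\neq0$.
\item $\rho$ is $J$-de Rham, and its two $\sigma$-Hodge--Tate weights are distinct for each $\sigma\in J$.
\end{enumerate}
\end{theorem}

This is \cite[Conjecture 1.1.2]{QS}. The implication $(1)\Rightarrow(2)$ is \cite[Theorem 1.1.3]{QS}, and we prove the converse. The main theorem of that paper, \cite[Theorem 1.1.1]{QS}, says that $\rho$ is classical if it is $\sigma$-de Rham with distinct $\sigma$-weights and $\Pi(\rho)$ is already known to have vectors which are algebraic at all the other embeddings. Theorem \ref{main} produces such vectors from a condition on $\rho$ alone. Taking $J=\Sigma$, we get the following.

\begin{corollary}\label{classical}
Let $\rho$ be absolutely irreducible with $\Pi(\rho)\neq0$. If $\rho|_{\Gal_L}$ is de Rham with regular Hodge--Tate weights, then $\rho$ comes from a classical automorphic form on $G$ of tame level $K^v$.
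\end{corollary}

For modular curves, classicality theorems of this kind are due to Emerton \cite{Eme11} and, by a geometric method, to Pan \cite{Pan22,PanII}. After \cite{QS}, Matsumoto \cite{Mat} treated certain unitary Shimura surfaces with local fields $\Q_p$ and $\Q_{p^2}$. Jiang proved the analogue of Corollary \ref{classical} for Hilbert modular varieties, first in parallel weight \cite{Jia1} and then in all regular weights \cite{Jia2}. These classicality theorems concern representations which are de Rham at every embedding. In Theorem \ref{main} the Sen weights outside $J$ are arbitrary. They may be non-integral or equal, so $\rho$ need not be related to any classical form. For trianguline representations, Ding \cite[Remark 3.3]{Din14} observed that a statement like $(2)\Rightarrow(1)$ is predicted by Breuil's conjectures on locally analytic vectors.

\subsection{Overview of the proof of main results}
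Let $D_L$ be the non-split quaternion algebra over $L$. Let $\bar G$ be the definite inner form of $G$ with $\bar G(\bbA^\infty)=D_L^\times\times G^v$ which uniformizes the supersingular locus. Let $\lambda$ be the system of Hecke eigenvalues of $\rho$, and put
\[
\bar X=\bar G(\Q)\backslash\bar G(\bbA^\infty)/K^v,\qquad \check\Pi(\rho)=\cC(\bar X,E)[\lambda],
\]
where $\cC$ denotes continuous functions. This is a Banach representation of $D_L^\times$. We enlarge $J$ by one embedding $\sigma$ at a time, in two steps.

In the first step we show that $\Pi(\rho)$ or $\check\Pi(\rho)$ has vectors algebraic along $J\cup\{\sigma\}$. Following Pan, Qiu and Su write the Fontaine operator at $\sigma$ as a composite $\bar d\circ d$ of differential operators on the flag variety. If neither representation has such vectors, we prove that both factors become invertible after passing to derived $\lambda$-eigenspaces and derived $J$-algebraic vectors. This is impossible when $\rho$ is $\sigma$-de Rham. We do not need to compute the cohomology of Igusa curves: a Taylor expansion is enough on the ordinary locus.

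In the second step we move partially algebraic vectors from $\check\Pi(\rho)$ back to $\Pi(\rho)$. Unless all embeddings have been used, these vectors are not automorphic forms, and the classical Jacquet--Langlands correspondence does not apply. We consider the surface
\[
Y=(\cX\times\Omega)/G^0,\qquad G^0=\{g\in\GL_2(L):|\det g|=1\},
\]
where $\cX$ is the perfectoid Shimura curve and $\Omega$ is the Drinfeld half plane. The graph of the Hodge--Tate period map gives projective lines of self-intersection $-2$ in $Y$, one for each supersingular point. A partially algebraic vector of $\check\Pi(\rho)$ therefore has a nonzero cycle class in $H^2(Y)$, with suitable coefficients. On the other hand, this cohomology is controlled by the partially algebraic vectors of $\tilde H^1$. It is essential here to base change the curve to $\mathbb C_p$ through an embedding \emph{outside} $J\cup\{\sigma\}$, while the first step uses $\sigma$ itself.

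The cohomology of $Y$ is essentially the value on $\tilde H^1$ of Scholze's functor \cite{Sch18}. Our control of it is a partial version of the compatibility with locally analytic vectors due to Dospinescu and Rodr\'iguez Camargo \cite[Theorem 1.8]{DRC}. The cycle class imitates the $\ell$-adic fact that the identity is a direct summand of the composite of a Hecke operator with its dual \cite{FS}; the conservativity of such operators is used for Jacquet--Langlands purposes in \cite{vHS}. Fontaine operators are also combined with a change of inner form in \cite{Mat,Jia1}.

\subsection{Applications to the \texorpdfstring{$p$}{p}-adic Jacquet--Langlands correspondence}
The transfer used in the second step has a converse. We define partially algebraic vectors for $D_L^\times$ as for $\GL_2(L)$.

\begin{theorem}[Theorems \ref{transfer} and \ref{converse}]\label{JL}
Let $\rho:\Gal_F\to\GL_2(E)$ be continuous, absolutely irreducible and unramified almost everywhere. For every proper subset $J\subsetneq\Sigma$,
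\[
\Pi(\rho)^{J^c\hy\la,J\hy\lalg}\ne0\iff\check\Pi(\rho)^{J^c\hy\la,J\hy\lalg}\ne0 .
\]
In particular, $\Pi(\rho)\neq0$ if and only if $\check\Pi(\rho)\ne0$.
\end{theorem}

For $\GL_2(\Q_p)$ and $J=\varnothing$, related results are due to Howe \cite{How} and Pa\v{s}k\=unas \cite{Pas}. Theorems \ref{main} and \ref{JL} together give the quaternionic form of the conjecture.

\begin{corollary}\label{quat}
Let $\rho$ be as in Theorem \ref{JL}, with $\check\Pi(\rho)\ne0$, and let $J\subsetneq\Sigma$. Then $\check\Pi(\rho)^{J^c\hy\la,J\hy\lalg}\ne0$ if and only if $\rho$ is $J$-de Rham with distinct $J$-Hodge--Tate weights.
\end{corollary}

The case $J=\Sigma$ must be excluded in both statements, because a classical form which is a principal series at $v$ does not transfer to $\bar G$.

\subsubsection*{Organization of the paper}
Section \ref{s:hecke} contains the algebraic preliminaries. In \S\ref{s:curve} we state the results of \cite{QS} that we use, and study the two Newton strata. The transfer from $\bar G$ to $G$ is proved in \S\ref{s:transfer}, and Theorem \ref{main} in \S\ref{s:dR}. The transfer from $G$ to $\bar G$, which is not needed for Theorem \ref{main}, is proved in \S\ref{s:converse}.

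\subsubsection*{Notations and conventions}
Throughout, $\rho$ is as in Theorem \ref{JL}. We abbreviate $\Pi^{J^c\hy\la,J\hy\lalg}$ to $\Pi^{(J)}$, and put $\Pi^{J^c\hy\la}=(\Pi^{\la})^{\frg_J}$. The letter $K$ denotes a compact open subgroup of $\GL_2(L)$. Its Iwasawa algebra is $\Lambda=\cO_E[[K]][1/p]$, and its algebra of locally $\Q_p$-analytic distributions is $D(K)$. Objects attached to $D_L^\times$ carry a check, with $\check K=\cO_{D_L}^\times$. We may enlarge $E$ freely. We put $C=\widehat{\bar L}$ and omit Tate twists over $C$. The cyclotomic character has Hodge--Tate weight $-1$.

\section{Hecke eigenspaces and locally \texorpdfstring{$J$}{J}-algebraic vectors}\label{s:hecke}
In this section we turn the vanishing of $\Pi(\rho)^{(J)}$ into the acyclicity of certain Koszul complexes. The second property is the one that passes through exact sequences.

\subsection{Hecke operators}
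Let $S\ni p$ be a finite set of primes outside which $F$ and $\rho$ are unramified and $K^v$ is hyperspecial. The field $F$ is the compositum of $F^+$ and an imaginary quadratic field. Let $y$ run through the places of $F$ above those primes outside $S$ which split in this quadratic field. They have density one. Let $q_y$ be the norm of $y$, and let $T_y,S_y$ be the usual Hecke operators, normalized so that the Eichler--Shimura relation reads $\Fr_y^2-T_y\Fr_y+q_yS_y=0$. Put $\T=\cO_E[T_y,S_y^{\pm1}]_y$, and define $\lambda:\T\to\cO_E$ by
\[
\lambda(T_y)=\tr\rho(\Fr_y),\qquad q_y\lambda(S_y)=\det\rho(\Fr_y).
\]
Then $\tilde H^1[\lambda]\cong\rho\ox_E\Pi(\rho)$; see \cite[\S 3.5]{QS}.

Let $M$ and $\check M$ be the continuous duals of $\tilde H^1$ and $\cC(\bar X,E)$. The $\Lambda$-module $M$ is finitely generated. The $\check\Lambda$-module $\check M$ is finite free, since $\bar X$ is a finite union of free $\check K$-orbits. Recall also that $\tilde H^i=0$ for $i\ge2$.

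\begin{lemma}\label{eis}
There is $t\in\T$ with $\lambda(t)\ne0$ such that $t\tilde H^0=0$ and, for every $K$, the endomorphism $t$ of $M$ factors through a finite free $\Lambda$-module.
\end{lemma}
\begin{proof}
Put $t_y=T_y^2-(q_y+1)^2S_y$. The group $G(\bbA^\infty)$ permutes the connected components of the Shimura tower through an abelian quotient. So on $\tilde H^0$ we have $T_y=(q_y+1)\tau$ and $S_y=\tau^2$ for a translation $\tau$. Hence $\tilde H^0$ is killed by $t_y$ and by its transpose $S_y^{-2}t_y$.

Suppose that $\lambda(t_y)=0$ for all $y$. Then $\Fr_y$ has trace $2+q_y+q_y^{-1}$ on the semisimple representation $\End(\rho)$. By the Chebotarev density theorem, $\End(\rho)$ contains the trivial character twice, contrary to Schur's lemma. So we can fix $y$ with $\lambda(t_y)\ne0$.

An abstract $\Lambda$-module $N$ defines a local system on the compact Riemann surface $X=X_{K^vK}(\mathbb C)$. There is a Hecke equivariant universal coefficient spectral sequence
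\[
\Ext^a_\Lambda((\tilde H^b)',N)\Longrightarrow H^{a+b}(X,N).
\]
The kernel of the differential $\Ext^1_\Lambda(M,N)\to\Ext^3_\Lambda((\tilde H^0)',N)$ is a subquotient of $H^2(X,N)$. Poincar\'e duality identifies this group with $H_0(X,N)=(\tilde H^0)'\ox_\Lambda N$, with transposed Hecke action. Thus $t=t_y^2$ kills $\Ext^1_\Lambda(M,N)$ for every $N$. Apply this to a presentation $0\to N\to\Lambda^n\to M\to0$.
\end{proof}

We fix such a $t$. It kills $\Ext^i_\Lambda(M,-)$ and $\Tor_i^\Lambda(-,M)$ for $i>0$. In particular, the functor $\Hom_\Lambda(M,-)[1/t]$ is exact.

\subsection{Negligible complexes}
Since $M$ and $\check M$ are noetherian, we can choose $f_1,\dots,f_r\in\ker\lambda$ with $f_1=t-\lambda(t)$ and
\[
(f)M=(\ker\lambda)M,\qquad (f)\check M=(\ker\lambda)\check M,\qquad\text{where }(f)=(f_1,\dots,f_r).
\]
For a complex $X$ of $\T$-modules, or of sheaves of $\T$-modules, let $\Kos_m(X)$ be the cohomological Koszul complex $[X\to X^r\to\cdots\to X]$ of $f^m=(f_1^m,\dots,f_r^m)$. Put $\Kos=\Kos_1$.

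\begin{definition}
A complex $X$ over $\T[1/p]$ is \emph{negligible} if $\Kos(X)$ is acyclic.
\end{definition}

We will use the following formal properties.
\begin{enumerate}[(a)]
\item Negligible complexes are stable under shifts, cones, direct summands and filtered colimits. A complex with negligible cohomology groups is negligible.
\item If $X$ is negligible then $\Kos_m(X)$ is acyclic, being a successive extension of copies of $\Kos(X)$.
\item The element $t$ is invertible on the cohomology of $\Kos_m(X)$. So $\Kos_m(X)\to\Kos_m(X[1/t])$ is a quasi-isomorphism.
\item If $H^i(X)[1/t]=0$ for $i<j$, then $H^j(\Kos_m X)=H^j(X)[f^m]$.
\end{enumerate}

\begin{lemma}\label{AR}
Let $Q$ be a coadmissible $D(K)$-module with a commuting action of $\T$. Let $Q'$ be a $\T$-stable closed submodule contained in $(f)^nQ$ for every $n$. Then $Q'=(f)Q'$.
\end{lemma}
\begin{proof}
By \cite{ST03}, $D(K)$ is an inverse limit of noetherian Banach algebras $D_j$, flat over $D(K)$, and the equality can be checked after base change to each $D_j$. The Rees module $\bigoplus_n(f)^nQ_j$ is a quotient of $Q_j[X_1,\dots,X_r]$, so it is noetherian over $D_j[X_1,\dots,X_r]$. Its graded submodule $\bigoplus_nQ'_j$ is therefore finitely generated. In large degree this says $Q_j'=(f)Q_j'$.
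\end{proof}

We say that a $\Lambda$-module is \emph{of type $J$} if it underlies an abstract $D(K)$-module which, as a $\frg_J$-module, is a direct sum of copies of one $J$-algebraic representation. The same definition applies to $\check\Lambda$-modules.

\begin{proposition}\label{key}
Suppose $\Pi(\rho)^{(J)}=0$. If $N^\bullet$ is a complex of $\Lambda$-modules whose cohomology groups are of type $J$, then $\Hom_\Lambda(M,N^\bullet)$ is negligible. The same holds with $\check\Pi(\rho),\check\Lambda,\check M$ in place of $\Pi(\rho),\Lambda,M$.
\end{proposition}
\begin{proof}
By (a), (c) and the exactness of $\Hom_\Lambda(M,-)[1/t]$, it is enough to treat a single module $N$. Suppose that it is $V^*$-isotypic for $\frg_J$. The annihilator $\mathfrak a\subset U(\frg_J)$ of $V^*$ is finitely generated and stable under conjugation by $K$. So $D(K)\mathfrak a$ is a closed two-sided ideal. Put
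\begin{equation}\label{RQ}
R_V=D(K)/D(K)\mathfrak a,\qquad Q_V=R_V\ox_\Lambda M.
\end{equation}
By \cite[Theorem 7.1]{ST03}, the coadmissible module $Q_V/(f)Q_V$ is dual to the $V$-isotypic part of $\tilde H^1[\lambda]^{\la}$, which is zero. Hence $Q_V=(f)^nQ_V$ for all $n$.

Apply Lemma \ref{AR} to the modules of cycles in the homological Koszul complex $K_\bullet(f;Q_V)$. It shows that each homology group $H$ satisfies $H=(f)H=0$. As $t$ kills the higher Tor groups, $R_V\ox^{L}_\Lambda K_\bullet(f;M)$ is acyclic too. Since $N$ is an $R_V$-module,
\[
\Kos\bigl(R\Hom_\Lambda(M,N)\bigr)=R\Hom_{R_V}\bigl(R_V\ox_\Lambda^LK_\bullet(f;M),N\bigr)=0 .
\]
We conclude because $t$ kills the higher Ext groups. The proof for the free module $\check M$ is the same.
\end{proof}

For a $J$-algebraic representation $V$, write $\CE_V(X)=C^\bullet(\frg_J,V^*\ox_E X)$ for the Chevalley--Eilenberg complex. Both $\Kos_m$ and $\CE_V$ are built from finitely many copies of $X$, so they commute with stalks and with derived global sections.

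\begin{corollary}\label{CEH}
If $\Pi(\rho)^{(J)}=0$, then $\CE_V((\tilde H^1\hox_EC)^{\la})$ is negligible, for any embedding $E\to C$.
\end{corollary}
\begin{proof}
We have $(\tilde H^1\hox C)^{\la}=\Hom_\Lambda(M,\cC^{\la}(K,C))$. Here $\Lambda$ acts on functions by left translation and $\frg_J$ by right translation. Replace a $V^*$-valued function $\varphi$ by $g\mapsto g\varphi(g)$ and apply the locally analytic Poincar\'e lemma. We find that $\CE_V(\cC^{\la}(K,C))$ is a resolution of $V^*\ox\cC^{J^c\hy\la}(K,C)$, which is of type $J$.
\end{proof}

\section{The unitary Shimura curve at infinite level}\label{s:curve}
We first recall the intertwining operator, and then examine the supersingular and ordinary loci.

Let $\cX$ be the perfectoid Shimura curve of tame level $K^v$ over $C$, with period map $\pi_{\HT}:\cX\to\Fl=\bbP^1_C$. Choose an embedding $u:E\to C$. Let $\iota\in\Sigma$ be the element for which $u\circ\iota$ is the inclusion $L\subset C$. \emph{Every element of $\Sigma$ is $\iota$ for a suitable $u$}, whereas $\Pi(\rho)$ and $\check\Pi(\rho)$ do not involve $u$. In this section $J$ is a set with $\iota\notin J$, and $V$ is a $J$-algebraic representation. We extend scalars to $C$ through $u$ without changing notation.

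\subsection{The intertwining operator}
Let $\cO^{\la}$ be the sheaf of locally analytic sections of $\pi_{\HT*}\cO_\cX$, and let $\cO^{\sm}\subset\cO^{\iota^c\hy\la}\subset\cO^{\la}$ be the smooth sections and the sections killed by $\frg_\iota$. As in \cite[\S 3.2]{QS}, there are equivariant line bundles $\omega_\Fl^{(a,b)}$ on $\Fl$ and invertible $\cO^{\sm}$-modules $\omega^{(a,b),\sm}$ of modular forms. They satisfy
\begin{equation}\label{HTiso}
\omega_\Fl^{(a,b)}\ox_{\cO_\Fl}\cO^{\la}\cong\omega^{(-a,-b),\sm}\ox_{\cO^{\sm}}\cO^{\la}.
\end{equation}
The sheaves of differentials are $\Omega^1_\Fl=\omega_\Fl^{(-1,1)}$ and $\Omega^{1,\sm}=\omega^{(-1,1),\sm}$.

Let $\frn^0\subset\frb^0\subset\frg^0=\cO_\Fl\ox\frg_\iota$ be the universal nilpotent and Borel subalgebras. The sheaf $\cO^{\la}$ is killed by $\frn^0$. So $\frb^0/\frn^0$ gives an $\cO_\Fl$-linear action $\theta$ of the diagonal algebra $\frh\subset\frg_\iota$, commuting with $\GL_2(L)$. Write $\cO^{\la,\chi}$ for its eigensheaves. Fix $k\ge0$, let $V_\iota=(\Sym^k)^*\circ\iota$, and put
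\begin{gather*}
\cA=\cO^{\la,(0,-k)},\qquad \cA'=\cA\ox_{\cO^{\sm}}(\Omega^{1,\sm})^{\ox k+1},\\
\cA^s=\cA'\ox_{\cO_\Fl}(\Omega^1_\Fl)^{\ox k+1}\cong\cO^{\la,(-k-1,1)},\\
\cE_0=\omega^{(0,-k),\sm}\ox_{\cO^{\sm}}\cO^{\iota^c\hy\la},\qquad
\cE_1=\omega^{(-k-1,1),\sm}\ox_{\cO^{\sm}}\cO^{\iota^c\hy\la}.
\end{gather*}

\begin{theorem}[Qiu--Su]\label{QS1}
The following hold, equivariantly for $\T$ and $\GL_2(L)$.
\begin{enumerate}[(i)]
\item $H^i(\Fl,\cO^{\la})\cong(\tilde H^i\hox_EC)^{\la}$. The sheaf $\cO^{\la}$ has no higher $\frh$-cohomology for the action $\theta$.
\item There is a continuous $\cO_\Fl$-linear map $d:\cA\to\cA'$. Put $\DR=[\cA\xrightarrow{d}\cA']$. There is an exact sequence of complexes
\[
0\to[V_\iota\ox\cE_0\to V_\iota\ox\cE_1]\to\DR\xrightarrow{\ \bar d\ }\DR\ox_{\cO_\Fl}(\Omega^1_\Fl)^{\ox k+1}\to0 .
\]
Let $u^+\in\frg_\iota$ be the standard nilpotent element and $x$ the standard coordinate, so that $u^+x=1$. Where $x$ is regular, $\bar d$ is a nonzero multiple of $(u^+)^{k+1}\ox(dx)^{k+1}$.
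\item Put $I=\bar d\circ d:\cA\to\cA^s$. If $\rho$ is $\iota$-de Rham with $\iota$-Hodge--Tate weights $0,k+1$, then $H^1(\Fl,\cA)[\lambda]\cong\Pi(\rho)^{\la}\hox_EC$, and $I$ is zero on this space.
\end{enumerate}
\end{theorem}

Part (i) is \cite[Theorems 3.5.1 and 3.5.2, proof of Lemma 5.1.2]{QS}, and (ii) is \cite[Theorems 4.1.3 and 4.1.4]{QS}. In (iii), $H^1(\Fl,\cA)[\lambda]$ is the weight zero part of $(\rho\ox C)\hox\Pi(\rho)^{\la}$, and $I$ is a nonzero multiple of the Fontaine operator of $\rho$. This is \cite[Theorems 5.1.3 and 5.4.2]{QS}, in the form for all locally analytic vectors given in the proof of \cite[Theorem 5.4.3]{QS}.

\begin{lemma}\label{coherent}
If $\Pi(\rho)^{(J\cup\{\iota\})}=0$, then $\CE_VR\Gamma(\Fl,\cE_i)$ is negligible for $i=0,1$.
\end{lemma}
\begin{proof}
We compute $\CE_{V_\iota}(\cO^{\la})$; compare \cite[Theorem 3.5.4]{QS}. It is the cohomology complex of the Lie algebroid $\frg^0$ with coefficients in $V_\iota^*\ox\cO^{\la}$. We use the Hochschild--Serre spectral sequences for the ideals $\frn^0\subset\frb^0$.

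The $\frn^0$-cohomology is $\omega_\Fl^{(0,k)}\ox\cO^{\la}$ in degree $0$ and $\omega_\Fl^{(k+1,-1)}\ox\cO^{\la}$ in degree $1$. By Theorem \ref{QS1}(i), the $\frb^0/\frn^0$-cohomology of $\cO^{\la}$ is $\cO^{\la,(0,0)}$ in degree $0$. By Theorem \ref{QS1}(ii) for $k=0$, the $\frg^0/\frb^0$-cohomology of this sheaf is $\cO^{\iota^c\hy\la}$ in degree $0$. In view of \eqref{HTiso}, we obtain a triangle
\[
\cE_0\to\CE_{V_\iota}(\cO^{\la})\to\cE_1[-1].
\]
The action $\theta$ on $\cO^{\la}$ induces the characters $(0,-k)$ on $\cE_0$ and $(-k-1,1)$ on $\cE_1$.

Apply $\Kos\CE_VR\Gamma(\Fl,-)$. The middle term becomes acyclic, by Theorem \ref{QS1}(i), Corollary \ref{CEH} for $V\ox V_\iota$, and $t\tilde H^0=0$. So the connecting maps are isomorphisms. Since $\theta$ acts by different characters on their source and target, both vanish.
\end{proof}

\subsection{The supersingular locus}
Let $\Omega=\Fl\setminus\bbP^1(L)$. Let $\cM$ be the height zero part of the Lubin--Tate space at infinite level, which is also the height zero part of the Drinfeld space at infinite level. It has an action of $G^0\times\check K$. The map $\pi_{\HT}:\cM\to\Omega$ is a $\check K$-torsor, and the Gross--Hopkins map $\pi_{\GM}:\cM\to\Fl'=\bbP^1_C$ is a $G^0$-torsor. We regard $\cO_\cM$ as a sheaf on $\Omega$. We use the following facts, which are stated or proved in \cite[\S 4.3]{QS}.

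\begin{enumerate}[(S1)]
\item There is a Hecke and $G^0$-equivariant isomorphism $\pi_{\HT}^{-1}(\Omega)\cong(\cM\times\bar X)/\check K$ over $\Omega$. Hence $\cO^{\la}|_\Omega=\Hom_{\check\Lambda}(\check M,\cO_\cM^{\la})$.
\item There is an equivariant isomorphism $\pi_{\HT}^*T_\Omega\cong\pi_{\GM}^*\Omega^1_{\Fl'}$, where $T_\Omega$ is the tangent bundle \cite[Corollary 4.3.3]{QS}.
\item There is a bijection $V\leftrightarrow\check V$ between $J$-algebraic representations of $\GL_2(L)$ and of $D_L^\times$, with equivariant isomorphisms $V\ox\cO_\cM\cong\check V\ox\cO_\cM$. They are induced by a period matrix $P\in\prod_{\eta\in J}\GL_2(\cO(\cM))$. For a suitable identification of the algebraic groups over $C$, we have $g(P)=Pg$ for $g\in G^0$ and $\check g(P)=\check g^{-1}P$ for $\check g\in\check K$.
\item The subsheaves $\cO_\cM^{\la}$ and $\cO_\cM^{J^c\hy\la}$ are the same for the two groups \cite[Proposition 4.3.6]{QS}.
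\item Over $\Omega$ the map $d$ is surjective, with kernel $\Hom_{\check\Lambda}(\check M,\cN)$. Here $\cN\subset\cO_\cM^{\la}$ is the $\check\frg_\iota$-isotypic part for the algebraic representation of highest weight $(0,-k)$ \cite[Corollary 4.3.13 and Theorem 4.3.14]{QS}.
\end{enumerate}
Facts (S3) and (S4) depend on the assumption $\iota\notin J$.

Call an affinoid $U\subset\Omega$ \emph{small} if it has a toric chart, its preimage in $\cM$ is affinoid perfectoid, and the $\check K$-smooth vectors are dense in $\cO_\cM(U)$. Small affinoids form a basis, stable under passing to rational subsets and hence under finite intersections. Let $\check K_n$ be a sequence of standard open subgroups of $\check K$. Let $\cC^{J^c\hy\an}(\check K_n)$ be the Banach space of $E$-valued $J^c$-analytic functions on $\check K_n$, as in \cite[\S 2.1]{QS}.

\begin{lemma}\label{transverse}
Let $U$ be small and $B=\cO_\cM(U)$.
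\begin{enumerate}[(i)]
\item The group $\varinjlim_nH^i_{\cont}(\check K_n,B\hox\cC^{J^c\hy\an}(\check K_n))$ is $B^{J^c\hy\la}$ for $i=0$, and zero for $i>0$.
\item Let $N$ be $B^{\la}$ or $\cN(U)$. Then $\CE_V(N)$ is a resolution of the $\check\Lambda$-module $\check V^*\ox N^{\check\frg_J}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $J=\varnothing$, this is the vanishing of higher locally analytic vectors over toric affinoids of local Shimura varieties \cite[Theorem 1.5]{DRC}. In general we have
\[
\cC^{\Sigma\hy\an}(\check K_n)=\cC^{J\hy\an}(\check K_n)\hox\cC^{J^c\hy\an}(\check K_n).
\]
Over $C$, the first factor is the ring of functions on an affinoid open subgroup $\mathbb K_n\subset\prod_{\eta\in J}\GL_2$. Choose a $\check K$-smooth matrix $P_0$ so close to $P$ that $PP_0^{-1}\in\mathbb K_n(B)$. If $\check g\in\check K_n$ fixes $P_0$, then $\check g(PP_0^{-1})=\check g^{-1}PP_0^{-1}$. So evaluation at $PP_0^{-1}$ is a retraction
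\[
B\hox\cC^{\Sigma\hy\an}(\check K_n)\to B\hox\cC^{J^c\hy\an}(\check K_n)
\]
which is $\check K_m$-equivariant for some $m\ge n$. A class of positive degree with $J^c$-analytic coefficients dies with $\Sigma$-analytic coefficients at some stage $n$. By the retraction, it dies with $J^c$-analytic coefficients at stage $m$.

(ii) The space $N$ is stable under multiplication by the entries of $P^{\pm1}$. By (S3), $\CE_V(N)\cong\check V^*\ox C^\bullet(\frg_J,N)$. By \cite[Theorem 4.3.5]{QS}, any finite set of elements of $N$ can be expanded as convergent power series in the entries of $P-P_0$, with coefficients in $N^{\check\frg_J}$. Here $P_0$ is any sufficiently close $\check K$-smooth approximation of $P$. By (S4), $\frg_J$ kills $P_0$ and the coefficients. On the variables $P$ it acts by a frame of invariant vector fields. Thus $C^\bullet(\frg_J,N)$ is the de Rham complex in these variables. A closed form of positive degree can be integrated term by term, and the primitive converges once $P_0$ is close enough to $P$.
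\end{proof}

\begin{corollary}\label{ss}
\begin{enumerate}[(i)]
\item If $\check\Pi(\rho)^{(J)}=0$, then $\CE_V(\cO^{\la})|_\Omega$ is negligible.
\item If $\check\Pi(\rho)^{(J\cup\{\iota\})}=0$, then $\CE_V(\DR)|_\Omega$ is negligible.
\end{enumerate}
\end{corollary}
\begin{proof}
By (S5), we may replace $\DR|_\Omega$ by $\ker d$. By (S1) and (S5), the sections of the two complexes over a small $U$ are then $\Hom_{\check\Lambda}(\check M,\CE_V(N))$, with $N=B^{\la}$ and $N=\cN(U)$ respectively. The module $\check V^*\ox N^{\check\frg_J}$ is of type $J$ in the first case, and of type $J\cup\{\iota\}$ in the second. Apply Lemma \ref{transverse}(ii) and Proposition \ref{key}.
\end{proof}

\subsection{The ordinary locus}
The closed subset $\bbP^1(L)\subset\Fl$ is profinite. On a profinite set, taking global sections is exact, and global sections surject onto each stalk. So if a bounded complex of sheaves $\cK$ on $\Fl$ is acyclic on $\Omega$, then
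\begin{equation}\label{profinite}
H^j(\Fl,\cK)=\Gamma(\bbP^1(L),\cH^j(\cK)),
\end{equation}
and this group vanishes only if $\cH^j(\cK)=0$.

The next lemma says that the stalks of interest are controlled by their horizontal elements. It uses the Taylor expansions of Berger--Colmez \cite{BC} and Pan \cite{Pan22}.

\begin{lemma}\label{taylor}
Let $a\in\bbP^1(L)$ and $\partial\in\frg_\iota$. Let $x\in\cO_{\Fl,a}$ satisfy $x(a)=0$ and $\partial x=1$. Let $\cK$ be $\Kos\CE_V(\DR)$ or $\Kos_m\CE_V(\cO^{\la})$, and let $\alpha$ be a continuous $\cO_\Fl$-linear endomorphism of $\cK$. If $\alpha$ kills the kernel of $\partial$ on $H^j(\cK_a)$, then it kills $H^j(\cK_a)$.
\end{lemma}
\begin{proof}
Since $\iota\notin J$, the differential $\delta$ of $\cK$ is $\cO_\Fl$-linear and commutes with $\partial$. It is also continuous. Take discs $U_l$ shrinking to $a$, and standard open subgroups $K_l$ stabilizing $U_l$ and shrinking to $1$. Then $\cK^i_a=\varinjlim_lB^i_l$, where $B^i_l$ is the Banach space of $K_l$-analytic sections over $U_l$. We define the norms using fixed local trivializations of the line bundles. The transition maps are then contracting, $\partial$ is bounded on each $B^i_l$, and the norm of multiplication by $x$ on $B^i_l$ tends to $0$.

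Represent a class by $s\in B^j_l$ with $\delta s=0$. For a large $l'$, the series
\[
c_n=\frac1{n!}\sum_{i\ge0}\frac{(-x)^i}{i!}\,\partial^{n+i}s\qquad(n\ge0)
\]
all converge in $B^j_{l'}$, and $\|c_n\|\le R^{n+1}$ for some constant $R$. They lie in the closed subspace $W\subset B^j_{l'}$ of sections killed by $\delta$ and $\partial$. Moreover, $s=\sum_nx^nc_n$ at a later stage.

For $l''\ge l'$, consider the Banach space
\[
W_{l''}=\{(b,c)\in B^{j-1}_{l''}\times W:\ \delta b=\alpha c\text{ on }U_{l''}\}.
\]
By hypothesis, $W$ is the union of the images of the $W_{l''}$. By the Baire category theorem and the open mapping theorem, one of the projections $W_{l''}\to W$ is surjective and open. So $\alpha c_n=\delta b_n$ with $b_n\in B^{j-1}_{l''}$ and $\|b_n\|\le R'^{\,n+1}$ for some $R'$. The series $b=\sum_nx^nb_n$ converges at a later stage, and $\delta b=\alpha s$.
\end{proof}

\section{A Jacquet--Langlands transfer}\label{s:transfer}
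In this section we transfer partially algebraic vectors from $\bar G$ to $G$. We keep the notation of \S\ref{s:curve}, including the assumption $\iota\notin J$. All spaces are regarded as small $v$-stacks over $C$ \cite{Sch17}. Cohomology is $v$-cohomology, and $\cO$ is the completed structure sheaf.

\subsection{The supersingular lines}
Put
\[
\frP=[(\Fl\times\Omega)/G^0],\qquad Y=[(\cX\times\Omega)/G^0].
\]
The period map gives $Y\to\frP$. Let $i:\Delta=[\Omega/G^0]\to\frP$ be the diagonal, and put $Z=Y\times_\frP\Delta$. Replacing $\Omega$ by $\cM$ gives a $\check K$-torsor over $\frP$. By (S1), its pullback to $Z$ is
\begin{equation}\label{lines}
(\cX\times_\Fl\cM)/G^0\cong(\bar X\times\cM)/G^0=\bar X\times\Fl'.
\end{equation}
Thus $Z$ is a finite disjoint union of projective lines.

Let $\cV$ be a unitary Banach representation of $\check K$ over $E$, with unit ball $\cV^\circ$. Through the torsor it defines sheaves on $\frP$,
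\[
\cV^\circ=\varprojlim_s\cV^\circ/p^s,\qquad \cV\hox\cO=\bigl(\varprojlim_s\cV^\circ/p^s\ox_{\cO_E}\cO^+/p^s\bigr)[1/p].
\]
We use the same names for their pullbacks. By \eqref{lines},
\begin{equation}\label{H0Z}
H^0(Y,i_*\cV^\circ)=H^0(Z,\cV^\circ)=\cC(\bar X,\cV^\circ)^{\check K}.
\end{equation}

We need the Hecke action on the level of complexes. Put $G^S=G(\bbA^{\infty,S})$, and let $K^S\subset G^S$ be the part of $K^v$ outside $S$. Let $\cX^\infty$ be the limit of the perfectoid curves obtained by shrinking $K^S$. Then $\pi_{\HT}$ factors through $\cX\to[\cX^\infty/G^S]$, a fibration with discrete fibre $G^S/K^S$. For a sheaf $\cF$ on $[([\cX^\infty/G^S]\times\Omega)/G^0]$, we therefore have
\[
R\Gamma(Y,\cF)=R\Hom(\Z[G^S/K^S],\cF),
\]
and the Hecke algebra acts through the first argument. In particular, $R\Gamma(Y,-)$ is a functor from $D^+(\frP,\cO_E)$ to $D^+(\T)$. The same applies to the base change of $Y$ to any stack over $\frP$. The identification \eqref{H0Z} is $\T$-equivariant by (S1).

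\begin{lemma}\label{gysin}
There is a morphism $\gamma:i_*\cV^\circ\to\cV^\circ[2]$ in $D^+(\frP,\cO_E)$ whose restriction to $\Delta$ is the cup product with $c_1(T_\Omega)\in H^2(\Delta,\Z_p)$.
\end{lemma}
\begin{proof}
Let $j$ be the inclusion of the open complement of $\Delta$, and let $\cQ=\Z/j_!\Z$, a flat sheaf. The line bundle $\cO(\Delta)$ on $\frP$ is trivialized outside $\Delta$ by its canonical section, and it restricts to $T_\Omega$ on $\Delta$. It therefore defines a morphism $\cQ\to\mathbb G_m[1]$. Composing with the boundary map of the Kummer sequence
\[
0\to\Z_p(1)\to\varprojlim_{x\mapsto x^p}\mathbb G_m\to\mathbb G_m\to0
\]
gives $\cQ\to\Z_p[2]$, and hence $\cQ\ox\cV^\circ\to\cV^\circ[2]$. On $\Delta$ we have $\cQ=\Z$, and this morphism is $c_1(T_\Omega)$.

The $v$-topos is replete \cite[\S 3]{BS}, so the target is derived $p$-complete. It remains to identify the derived $p$-completion of the source with $i_*\cV^\circ$. For this it suffices to show $\cQ\ox\cF\cong i_*i^*\cF$ for the locally constant sheaves $\cF=\cV^\circ/p^s$. We check this on a strictly totally disconnected perfectoid space $T\to\frP$ on which $\cF$ is constant. The preimage of $\Delta$ in $T$ is closed and stable under generization, so it comes from a closed subset of the profinite set $\pi_0(T)$. A locally constant function on this subset extends to $\pi_0(T)$. A locally constant function on $T$ which vanishes on it has open and closed support in the complement, so it is a section of $j_!j^*\cF$. This proves the claim.
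\end{proof}

\subsection{Cohomology of the surface}
Fix a $J$-algebraic representation $\check V$ of $D_L^\times$, corresponding to $V$ under (S3). Let $\cC_n$ be the space of functions $\check K\to E$ which are $J^c$-analytic on each coset of $\check K_n$, with the left translation action. Put $\cV_n=\check V^*\ox\cC_n$.

\begin{proposition}\label{surface}
If $\Pi(\rho)^{(J)}=0$, then $\varinjlim_nR\Gamma(Y,\cV_n\hox\cO)$ is negligible.
\end{proposition}
\begin{proof}
For an affinoid $U\subset\Omega$ and a compact open subgroup $K\subset G^0$ stabilizing it, put
\[
Y(U,K)=[(\cX\times U)/K],\qquad \bbH(U,K)=\varinjlim_nR\Gamma(Y(U,K),\cV_n\hox\cO).
\]
The group $G^0$ acts on the Bruhat--Tits tree with an edge $[v_0,v_1]$ as fundamental domain. Let $K_{v_i}$ be the stabilizer of $v_i$. Let $U_{v_i}\subset\Omega$ be the affinoid lying over the closed ball of radius $1/2$ around $v_i$. Then $Y$ is the union of the open substacks $Y(U_{v_0},K_{v_0})$ and $Y(U_{v_1},K_{v_1})$, whose intersection is $Y(U_{v_0}\cap U_{v_1},K_{v_0}\cap K_{v_1})$. So it suffices to show that every $\bbH(U,K)$ is negligible.

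For $K'\subset K$ open, the trace map makes $\bbH(U,K)$ a direct summand of $\bbH(U,K')$. After shrinking $K$ and taking a finite cover of $U$, we may therefore assume that $U$ is small. Let $\tilde U\subset\cM$ be its preimage and $B=\cO(\tilde U)$.

Consider the $K\times\check K$-torsor $\cX\times\tilde U\to Y(U,K)$. The cohomology of $\cO$ on $\cX$ is computed by the \v{C}ech complex of a finite affinoid perfectoid cover. By the primitive comparison theorem \cite{Sch13}, this is a strict complex of Banach spaces with cohomology $\tilde H^b\hox_EC$. Completed tensor product with a Banach space commutes with the cohomology of such a complex. Hence the Cartan--Leray spectral sequence of the torsor reads
\[
H^a_{\cont}(K\times\check K,\tilde H^b\hox B\hox\cV_n)\Longrightarrow H^{a+b}(Y(U,K),\cV_n\hox\cO).
\]
After inverting $t$, only the row $b=1$ survives. This row is the cohomology of the double complex $C^\bullet_{\cont}(K,\tilde H^1\hox N_n^\bullet)$, where
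\[
N_n^\bullet=C^\bullet_{\cont}(\check K,B\hox\cV_n)
\]
is a complex of unitary Banach representations of $K$.

For any such representation $N$, we have $H^a_{\cont}(K,\tilde H^1\hox N)=\Ext^a_\Lambda(M,N)$. Indeed, a resolution of $M$ by finite free modules is dual to a strict resolution of $\tilde H^1$ by finite sums of copies of $\cC(K,E)$, and $\cC(K,N)$ is acyclic with invariants $N$. Since $t$ kills the higher Ext groups and $M$ is finitely presented, we obtain
\[
H^{a+1}(\bbH(U,K))[1/t]\cong H^a\bigl(\Hom_\Lambda(M,\varinjlim_nN_n^\bullet)\bigr)[1/t].
\]

By (S3), $B\hox\cV_n\cong V^*\ox B\hox\cC_n$. By Shapiro's lemma and Lemma \ref{transverse}(i), $\varinjlim_nN_n^\bullet$ is then a resolution of $V^*\ox B^{J^c\hy\la}$, where the analytic vectors are taken for $\check K$. By (S4), they are also the locally $J^c$-analytic vectors for $K$. So this $\Lambda$-module is of type $J$, and Proposition \ref{key} finishes the proof.
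\end{proof}

\subsection{From the definite group to the Shimura curve}

\begin{theorem}\label{transfer}
Let $J\subsetneq\Sigma$. If $\check\Pi(\rho)^{(J)}\ne0$, then $\Pi(\rho)^{(J)}\neq0$.
\end{theorem}
\begin{proof}
Since $J\ne\Sigma$, we can choose $u$ so that $\iota\notin J$. For some $\check V$, there is a nonzero locally $J^c$-analytic vector in $\check V^*\ox\check\Pi(\rho)$. After scaling, its orbit map is a nonzero element
\[
\phi\in\cC(\bar X,\cV_{n_0}^\circ)^{\check K}
\]
for some $n_0$, and $\phi$ is killed by $f_1,\dots,f_r$. By \eqref{H0Z}, $\phi$ lies in $H^0(\Kos R\Gamma(Y,i_*\cV^\circ_{n_0}))$. So the class $\gamma(\phi)\in H^2(Y,\cV_{n_0}^\circ)$ lifts to $H^2(\Kos R\Gamma(Y,\cV^\circ_{n_0}))$.

Suppose that $\Pi(\rho)^{(J)}=0$. By Proposition \ref{surface}, the lift dies in $H^2(\Kos R\Gamma(Y,\cV_n\hox\cO))$ for some $n\ge n_0$. Hence $\gamma(\phi)$ maps to zero in $H^2(Y,\cV_n\hox\cO)$.

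Choose $\xi\in\bar X$ with $\phi(\xi)\ne0$. Since $\cV_{n_0}\to\cV_n$ is injective, there is a continuous linear form $\ell:\cV_n\to E$ with $\ell(\phi(\xi))=1$. Pull back along the map $\{\xi\}\times\Fl'\to Z$ of \eqref{lines}. There the $\check K$-torsor is trivial, and $\phi$ is the constant section $\phi(\xi)$. By Lemma \ref{gysin} and (S2), the class $\gamma(\phi)$ pulls back to $\phi(\xi)\cdot c_1(\Omega^1_{\Fl'})$. Applying $\ell$, we find that $c_1(\Omega^1_{\Fl'})$ vanishes in
\[
H^2(\Fl',\cO)\cong H^2(\Fl',\Z_p)\ox_{\Z_p}C .
\]
This is absurd, since $\Omega^1_{\Fl'}$ has degree $-2$.
\end{proof}

\section{De Rhamness and partial classicality}\label{s:dR}
We now bring in the Fontaine operator and prove Theorem \ref{main}.

\subsection{Adding one embedding}

\begin{proposition}\label{dichotomy}
Let $\sigma\notin J$ and $J'=J\cup\{\sigma\}$. Suppose that $\rho$ is $\sigma$-de Rham with $\sigma$-Hodge--Tate weights $0,k+1$, where $k\ge0$. If $\Pi(\rho)^{(J')}=0$ and $\check\Pi(\rho)^{(J')}=0$, then $\Pi(\rho)^{(J)}=0$.
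\end{proposition}
\begin{proof}
Choose $u$ so that $\iota=\sigma$, and let $V$ be a $J$-algebraic representation. Applying $\Kos\CE_V$ to Theorem \ref{QS1}(ii) gives an exact sequence of complexes of sheaves
\[
0\to\cK_0\to\cK\xrightarrow{\ \bar d\ }\cK\ox_{\cO_\Fl}(\Omega^1_\Fl)^{\ox k+1}\to0,\qquad \cK=\Kos\CE_V(\DR).
\]
By Corollary \ref{ss}(ii), $\cK$ is acyclic on $\Omega$. So is its twist by a line bundle, and hence so is $\cK_0$. By Lemma \ref{coherent}, $R\Gamma(\Fl,\cK_0)=0$. It follows from \eqref{profinite} that $\cK_0$ is acyclic on all of $\Fl$. Thus $\bar d$ is a quasi-isomorphism.

Let $a\in\bbP^1(L)$ be the point $x=0$. By the local formula for $\bar d$, the operator $(u^+)^{k+1}$ is bijective on the cohomology of $\cK_a$. In particular $u^+$ is injective there. Lemma \ref{taylor} with $\alpha=1$ shows that $\cK_a$ is acyclic. Since $\GL_2(L)$ is transitive on $\bbP^1(L)$, the complex $\cK$ is acyclic.

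Consequently $d:\cA\to\cA'$ becomes a quasi-isomorphism under $\Kos\CE_VR\Gamma(\Fl,-)$. So does $\bar d:\cA'\to\cA^s$, by Lemma \ref{coherent}, because it is surjective with kernel $V_\iota\ox\cE_1$. The same is then true of $I=\bar d\circ d$.

The sheaves $\cA$ and $\cA^s$ embed in $\cO^{\la}$, so their global sections are killed by $t$. Taking $H^1$ and using properties (c) and (d), we see that $I$ induces an isomorphism
\[
\Hom_{\frg_J}\bigl(V,H^1(\Fl,\cA)[f]\bigr)\xrightarrow{\ \sim\ }\Hom_{\frg_J}\bigl(V,H^1(\Fl,\cA^s)[f]\bigr).
\]
By Theorem \ref{QS1}(iii), its kernel contains $\Hom_{\frg_J}(V,\Pi(\rho)^{\la})$. This space is therefore zero for every $V$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
If $\Pi(\rho)^{(J)}\neq0$, then $\Pi(\rho)^{(\{\sigma\})}\ne0$ for each $\sigma\in J$. By \cite[Theorem 1.1.3]{QS}, $\rho$ is then $\sigma$-de Rham with distinct $\sigma$-weights. This gives $(1)\Rightarrow(2)$.

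For the converse we use induction on $|J|$. For $J=\varnothing$, the assertion is the density of $\Pi(\rho)^{\la}$ in $\Pi(\rho)$ \cite[Theorem 7.1]{ST03}. It remains to prove the following statement.
\begin{quote}
Let $\sigma\notin J$ and $J'=J\cup\{\sigma\}$. If $\Pi(\rho)^{(J)}\ne0$ and $\rho$ is $\sigma$-de Rham with distinct $\sigma$-weights, then $\Pi(\rho)^{(J')}\ne0$.
\end{quote}

We first normalize the weights. The set $\pi_0(\cX)$ is a torsor under a compact abelian group which, through the determinant, is locally isomorphic to $\cO_L^\times$. Given $b\in\Z$, we may enlarge $E$ and choose a character of this group equal to $\sigma^b$ near $1$. It gives an invertible, locally algebraic element of $\tilde H^0$. On this element $\Gal_F$ acts by a character $\psi$, which is de Rham at $w$ with $\sigma$-weight $-b$. Cup product with it identifies $\Pi(\rho\ox\psi)$ with the twist of $\Pi(\rho)$ by a locally algebraic character. The statement above is unchanged by such a twist. So we may assume that the $\sigma$-weights are $0,k+1$ with $k\ge0$.

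Suppose that $J'\neq\Sigma$. By Proposition \ref{dichotomy}, one of $\Pi(\rho)^{(J')}$ and $\check\Pi(\rho)^{(J')}$ is nonzero. By Theorem \ref{transfer}, $\Pi(\rho)^{(J')}\neq0$ in either case.

Suppose that $J'=\Sigma$. Then the hypotheses are exactly those of \cite[Theorem 5.4.1]{QS}. That theorem, through \cite[Corollary 4.5.7]{QS}, shows that $\lambda$ is the system of eigenvalues of a classical form of cohomological weight and tame level $K^v$. As $\lambda(t)\ne0$, it occurs in $H^1$ of some $X_{K^vK}$ with coefficients in an algebraic local system. By \cite{Eme06}, it then occurs in the locally algebraic vectors of $\tilde H^1$. Hence $\Pi(\rho)^{(\Sigma)}\ne0$.

This proves Theorem \ref{main}. The last case also gives Corollary \ref{classical}.\qed

\section{Applications to the \texorpdfstring{$p$}{p}-adic Jacquet--Langlands correspondence}\label{s:converse}
In this section we prove the remaining half of Theorem \ref{JL}. To allow the Sen operator of $\rho$ to be scalar, we work with the thickened eigenspaces
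\[
H_m=\tilde H^1[f_1^m,\dots,f_r^m]\qquad(m\ge1).
\]

\subsection{The Sen operator on generalized eigenspaces}
Let $z\in\frg_\iota$ be the identity matrix. Let $\mathsf c\in U(\frg_\iota)$ be the Casimir element, normalized to act by $(n+1)^2$ on $\Sym^n$. By \cite[Corollaries 3.4.9 and 3.4.11]{QS}, the arithmetic Sen operator of $\cO^{\la}$ is $\Theta=\theta(\diag(1,0))$, and
\begin{equation}\label{alpha}
\alpha:=1+\theta(\diag(1,-1))=2\Theta-z+1\qquad\text{satisfies}\qquad\alpha^2=\mathsf c .
\end{equation}

\begin{lemma}\label{traceless}
There is an action of the matrix algebra $\mathrm M_2(E)$ on $H_m$ by continuous $\GL_2(L)$-equivariant operators such that, on $(H_m\hox C)^{\la}$, the matrix units satisfy $\sum_{i,j}e_{ij}\,\alpha\,e_{ji}=0$.
\end{lemma}
\begin{proof}
We may assume $H_m\ne0$. The completion of $\T$ acting on $\tilde H^1$ is topologically generated by the values of a continuous two-dimensional determinant of $\Gal_F$, unramified outside $S$. It is semilocal, and hence noetherian \cite[\S 3]{Che}. The space $H_m$ has a finite filtration whose graded pieces embed in finite sums of copies of $\tilde H^1[\lambda]$. So the Hecke algebra acts on $H_m$ through a finite local $E$-algebra $A$.

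By the Eichler--Shimura relation, the Galois action satisfies the Cayley--Hamilton identity of this determinant. As $\rho$ is absolutely irreducible, \cite[Theorem 2.22]{Che} shows that $A[\Gal_F]$ acts through a deformation $\rho_A:A[\Gal_F]\twoheadrightarrow\mathrm M_2(A)$ of $\rho$. This gives the action of $\mathrm M_2(E)$. By functoriality, $\Theta$ acts on $(H_m\hox C)^{\la}$ as the Sen operator of $\rho_A$, an element of $\mathrm M_2(A\ox_EC)$.

The trace of this element is the Sen operator of $\det\rho_A$. We have $\det\rho_A(\Fr_y)=q_yS_y$, and $S_y$ is the action of a central element. By class field theory, $\det\rho_A$ is therefore the inverse cyclotomic character times the Galois character attached to the action of the centre. Hence $\tr\Theta=z-1$; for $A=E$ this is the relation used in the proof of \cite[Theorem 5.4.2]{QS}. So $\alpha=2\Theta-\tr\Theta$ is a matrix of trace zero, and $\sum_{i,j}e_{ij}\alpha e_{ji}=\tr\alpha=0$.
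\end{proof}

\subsection{From the Shimura curve to the definite group}

\begin{theorem}\label{converse}
Let $J\subsetneq\Sigma$. If $\check\Pi(\rho)^{(J)}=0$, then $\Pi(\rho)^{(J)}=0$.
\end{theorem}
\begin{proof}
Choose $u$ so that $\iota\notin J$. Let $V$ be a $J$-algebraic representation, and put $\cK=\Kos_m\CE_V(\cO^{\la})$. By Corollary \ref{ss}(i) and property (b), $\cK$ is acyclic on $\Omega$. By Theorem \ref{QS1}(i), property (d) and \eqref{profinite},
\[
W_m:=\Hom_{\frg_J}\bigl(V,(H_m\hox C)^{\la}\bigr)=H^1(\Fl,\cK)=\Gamma(\bbP^1(L),\cH^1(\cK)).
\]

We claim that $\alpha$ kills $W_m$. Choose a coordinate $x$ on $\Fl$ whose pole lies in $\Omega$, so that $x$ is regular along $\bbP^1(L)$. Let $\partial,h\in\frg_\iota$ be the traceless elements acting on $\Fl$ as $d/dx$ and $2x\,d/dx$. Then $h-2x\partial$ is a section of $\frb^0$ with eigenvalues $\pm1$ at every point. Hence
\[
\alpha=1\pm(h-2x\partial)
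\]
away from the pole, and therefore on $W_m$. On the subspace $W_m^{\partial=0}$ we get $\alpha=1\pm h$. This subspace is stable under the matrix units of Lemma \ref{traceless}, and $h$ commutes with them. So on $W_m^{\partial=0}$,
\[
2\alpha=\sum_{i,j}e_{ij}\alpha e_{ji}=0 .
\]
For $a\in\bbP^1(L)$, the space $W_m^{\partial=0}$ surjects onto the kernel of $\partial$ on $H^1(\cK_a)$. Lemma \ref{taylor}, applied with the coordinate $x-x(a)$, shows that $\alpha$ kills $\cH^1(\cK)$. This proves the claim. By \eqref{alpha}, $\mathsf c$ kills $W_m$ for every $m$.

Let $R_V$ and $Q=Q_V$ be as in \eqref{RQ}. The quotient $Q/(f_1^m,\dots,f_r^m)Q$ is dual to the $V$-isotypic part of $H_m^{\la}$. The element $\mathsf c$ is central in $D(K)$ and fixed by the antipode. So $\mathsf cQ\subset(f)^mQ$ for all $m$, and Lemma \ref{AR} gives
\[
\mathsf cQ=\mathsf c\,(f)Q .
\]

The ring $R_V$ is dual to the $V$-isotypic part of $\cC^{\la}(K,E)$. The locally algebraic functions are dense in this space, and $\mathsf c$ is bijective on them because its eigenvalues are positive integers. Hence $\mathsf c$ is injective on $R_V$. By Lemma \ref{eis}, $t:Q\to Q$ factors through a finite free $R_V$-module, so $t$ kills the kernel of $\mathsf c$ on $Q$. The displayed equality now gives $tQ\subset(f)Q$. Since $t\equiv\lambda(t)\ne0$ modulo $f_1$, we get $Q=(f)Q$. Thus the $V$-isotypic part of $\Pi(\rho)^{\la}$ is zero.
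\end{proof}

Theorems \ref{transfer} and \ref{converse} together prove Theorem \ref{JL}; its last assertion is the case $J=\varnothing$. Corollary \ref{quat} then follows from Theorem \ref{main}.

\end{document}
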